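\documentclass{amsart}
\usepackage{amssymb,tikz}
\newtheorem{prop}{}[subsection]
\renewcommand{\theprop}{\thesubsection.\Alph{prop}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\GD}{\Delta}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Even ovals of patchworked curves and the convexity hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14P25; Secondary 52B20, 05C10}
\maketitle

\section*{Introduction}

Viro's combinatorial patchworking \cite{Viro} turns a triangulated triangle
with signs at the vertices into a curve in $\R P^2$, called a T-curve. If the
triangulation is convex, the T-curve is isotopic to an algebraic curve of the
same degree. Two questions go with this theorem. How much of the topology of
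algebraic curves can be reached in this way? And does anything new appear if
convexity is dropped? I show that, already for isotopy types in $\R P^2$, both
steps make a difference, and that the difference is a constant factor in the
degree.

The test is Ragsdale's problem \cite{Rag}: how many even ovals can a curve of
degree $2k$ have? She conjectured that the maximum is about $\frac32k^2$. The
inequalities of Harnack and Petrovsky \cite{Pet} allow about $\frac74k^2$.
Using convex T-curves, Itenberg \cite{It93} disproved the conjecture with the
constant $\frac{13}8$, Haas \cite{Haas95} reached $\frac53$, and Itenberg
\cite{It01} reached $\frac{27}{16}$. Santos \cite{San} obtained
$\frac{17}{10}$ with non-convex triangulations. Finally Brugall\'e \cite{Bru}
attained $\frac74$ by algebraic curves, gluing more complicated patches. His
paper surveys this history. As far as I know, no asymptotic upper bound better
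than $\frac74$ has been proved for T-curves.

I solve the problem for T-curves with $(2-o(1))k^2$ ovals, that is, for those
which approach the Harnack bound. The exact constants are
$$\tfrac53\ \text{ for convex T-curves},\qquad
\tfrac{17}{10}\ \text{ for all T-curves},$$
against $\frac74$ for algebraic curves. It follows that $\frac74$ cannot be
approached by T-curves of any kind. It also follows that some non-convex
T-curves are not isotopic to convex ones, and that some algebraic curves are
not isotopic to T-curves, even if the degree is allowed to grow by a fixed
factor $c>1$.

The earlier restrictions on T-curves which I know concern curves with exactly
the maximal number of ovals; see Haas \cite{Haas97}, Demory \cite{Dem} and, for
degree $8$, Geiselmann et al.\ \cite{G}. They say nothing once the degree is
raised by two. A gap of constant size was known for hypersurfaces of higher
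dimension (Bihan \cite{Bih}). The need for convexity was studied by De Loera
and Wicklin \cite{DW} and by Itenberg and Shustin \cite{IS}. I know of no
earlier isotopy type in $\R P^2$ which distinguishes convex T-curves from
arbitrary ones.

Several ingredients are borrowed. Twisted edges come from \cite{Haas97}, and
their relation to the kernel of a symmetric matrix over $\F$ from Renaudineau
and Shaw \cite{RS}. The count in Section \ref{s2.2} is close to those of
Itenberg and Demory, see \cite{Dem}. The fragment used in Section \ref{s5} is
Haas's multi-lucarne, which grew out of Itenberg's hexagon, and the constants
obtained there are those of Haas and Santos. The new part is the upper bounds.

Two problems are left open. I do not find the exact constant for T-curves which
are far from the Harnack bound; the curves of \cite{It01} show that in the
convex case it exceeds $\frac53$. And I do not decide whether the non-convex
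T-curves of Section \ref{s5} are isotopic to algebraic curves of the same
degree.

\tableofcontents

\section{T-curves with many even ovals}\label{s1}

This Section contains the statements and the idea of the proof. The proofs
start in Section \ref{s2}.

\subsection{T-curves}\label{s1.1}
Let $\GD$ be the triangle with vertices $(0,0)$, $(2k,0)$, $(0,2k)$. Let $\T$
be a triangulation of $\GD$ with integer vertices, each of which carries a
sign. Reflect $\T$ in the coordinate axes, changing the sign of a vertex
whenever its distance to the axis is odd. In each triangle whose vertices have
different signs, draw the midline which separates the signs. Identify the
antipodal points on the boundary of the square obtained. The midlines form a
curve in $\R P^2$, a {\it T-curve of degree\/} $2k$.

The triangulation, and the T-curve, are {\it primitive\/} if every integer
point of $\GD$ is a vertex. They are {\it convex\/} if the triangles of $\T$
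are the domains of linearity of a convex function. Neither property is assumed
unless it is stated.

All components of a T-curve of even degree are ovals. An oval is {\it even\/}
or {\it odd\/} according to the parity of the number of ovals which surround
it. The numbers of even and odd ovals are denoted by $p$ and $n$.

\subsection{The Main Theorem}

\begin{prop}[Main Theorem]\label{main}
For each $\varepsilon>0$ there is $\eta>0$ with the following property. If
$k>1/\eta$ and a T-curve of degree $2k$ has at least $(2-\eta)k^2$ ovals, then
$$\max(p,n)\le\left(\tfrac{17}{10}+\varepsilon\right)k^2 .$$
If, in addition, the T-curve is convex, then
$$\max(p,n)\le\left(\tfrac53+\varepsilon\right)k^2 .$$
\end{prop}

\begin{prop}[Sharpness]\label{sharp}
For every $k$ there is a primitive T-curve of degree $2k$ with
$2k^2+O(k^{3/2})$ ovals and $\max(p,n)=\frac{17}{10}k^2+O(k^{3/2})$. There is
also a primitive convex one with $2k^2+O(k^{3/2})$ ovals and
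$\max(p,n)=\frac53k^2+O(k^{3/2})$. If primitivity is not required, one may
prescribe which of $p$ and $n$ is the larger.
\end{prop}

\subsection{Corollaries}

\begin{prop}[Convexity matters]\label{corA}
There is $c>1$ such that, for every large $k$, some primitive T-curve of degree
$2k$ is not isotopic to any convex T-curve of degree at most $2ck$.
\end{prop}

\begin{prop}[Combinatorial patchworking is incomplete]\label{corB}
There is $c>1$ such that, for every large $k$, some nonsingular real algebraic
curve of degree $2k$ is not isotopic to any T-curve of degree at most $2ck$.
\end{prop}

\begin{prop}\label{corC}
There is $\varepsilon>0$ such that, for large $k$, every T-curve of degree $2k$
satisfies $\max(p,n)\le(\frac74-\varepsilon)k^2$.
\end{prop}

\subsection{Where the constants come from}\label{s1.4}
Call an integer point {\it even\/} if both its coordinates are even, and
{\it odd\/} otherwise. The triangle $\GD$ contains about $\frac12k^2$ even
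points and $\frac32k^2$ odd points. In the Harnack curve the odd points give
the even ovals.

It turns out that a T-curve close to the Harnack bound can gain further even
ovals only inside long quadrilaterals, which I call kites. The best kite
consists of two triangles of height $3$ with a common base. For each oval
gained it uses $2$ even points and $7$ odd ones. The rest of $\GD$ splits into
few convex pieces, so it contains, roughly, at least as many odd points as
even ones. If $x$ ovals are gained, then
$$\tfrac32k^2-7x\ \ge\ \tfrac12k^2-2x,\qquad\text{that is,}\qquad
x\le\tfrac15k^2 .$$
If the triangulation is convex, the rest of $\GD$ contains at least {\it twice\/}
as many odd points as even ones, and the same computation gives
$x\le\frac16k^2$. Figure \ref{fig} shows packings of kites which attain the two
bounds.

\begin{figure}[h]
\begin{tikzpicture}[scale=0.2]
\begin{scope}
\clip (-12,-8) rectangle (12,8);
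\foreach \a in {-3,...,3} \foreach \b in {-2,...,2}
{\draw[fill=gray!25,shift={(8*\a+4*\b,4*\b)}]
(-4,0)--(0,3)--(4,0)--(0,-3)--cycle;
\draw[dotted,shift={(8*\a+4*\b,4*\b)}] (-4,0)--(4,0);}
\end{scope}
\begin{scope}[shift={(28,0)}]
\clip (-12,-8) rectangle (12,8);
\foreach \a in {-4,...,3} \foreach \b in {-3,...,3}
{\draw[fill=gray!25,shift={(5*\a,2*\a+6*\b)}]
(0,0)--(3,3)--(9,0)--(6,-3)--cycle;
\draw[dotted,shift={(5*\a,2*\a+6*\b)}] (0,0)--(9,0);}
\end{scope}
\end{tikzpicture}
\caption{A convex packing of density $\frac34$ and a non-convex packing of
density $\frac9{10}$.}\label{fig}
\end{figure}

\section{Regions of a distribution of signs}\label{s2}

\subsection{Notation}\label{s2.1}
For integer points, $x\equiv y$ means congruence modulo $2$. Area is normalized
so that the smallest integer triangle has area $1$; thus $\GD$ has area $4k^2$.
A segment of rational slope is measured by the primitive integer vector of its
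direction, and an integer segment of length $1$ is called {\it primitive}.
All constants in $O(\cdot)$ are absolute.

Signs are elements of $\F$, with $0$ for plus. Let $\sigma$ be the distribution
of signs on the vertices of $\T$. Index the four quadrants by $u\in\F^2$ in
such a way that the copy of a vertex $x$ in the quadrant $u$ has the sign
$$\sigma_u(x)=\sigma(x)+\det(u,x).$$
Keep those edges of $\T$ at whose ends $\sigma_u$ takes equal values. A
connected component of the resulting graph is called a {\it region\/} in the
quadrant $u$. It is positive or negative according to the sign of its vertices,
and it is {\it inner\/} if it has no vertex on $\partial\GD$. Let $r_+$ and
$r_-$ be the numbers of positive and negative inner regions in all four
quadrants together.

The components of the complement of the T-curve correspond to the regions glued
along the boundary. There are $p$ components of one sign and $n+1$ of the
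other, and only $O(k)$ regions are not inner. Hence, up to errors $O(k)$, the
numbers $r_+$, $r_-$ are $p$, $n$ in some order. Define the {\it defect\/} by
$$D=\max\{k,\ 2k^2-r_+-r_-\}.$$

\subsection{Reduction to primitive triangulations}\label{s2.2}
I use the following standard operation. To {\it pull\/} a point of a
subdivision is to replace each cell containing it by the cones from this point
over the sides of the cell which do not contain it. Pulling preserves
convexity: one slightly lowers the convex function at the point.

\begin{prop}\label{prim}
Any triangulation with signs can be refined to a primitive one in such a way
that $r_+$ and $r_-$ change by $O(D)$ and convexity, if present, is preserved.
\end{prop}

\begin{proof}
Call an edge {\it even\/} if its ends are congruent. Its ends then have equal
signs in all quadrants or different signs in all quadrants. Call it
{\it concordant\/} in the first case and {\it discordant\/} in the second. Let
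$C$ be the number of concordant edges. Let $Z$ be the number of integer points
of $\GD$ which are neither vertices nor midpoints of even edges.

Order the triangles so that each, except the first, has a common edge with an
earlier one. Order the vertices by first appearance. A vertex $v$, other than
the first three, appears in a triangle $vab$, where $ab$ is an edge of an
earlier triangle. If $v$ is the earliest vertex of a region in the quadrant
$u$, then $\sigma_u(a)=\sigma_u(b)\ne\sigma_u(v)$. The number of such $u$ is at
most $1+e(v)$, where $e(v)$ counts the discordant edges among $va$, $vb$, and
the edge $ab$ if it is concordant. Indeed, if $v$, $a$, $b$ are pairwise
non-congruent, there is one such $u$. If exactly two of them are congruent,
there are none, or there are two and $e(v)=1$. If all are congruent, there are
none, or there are four and $e(v)=3$. No even edge is counted twice in
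$\sum e(v)$.

A vertex joined to an earlier one by a path of concordant edges is not the
earliest vertex of any region. A connected planar graph with $m$ vertices has
at most $3(m-1)$ edges, so there are at least $C/3$ such vertices. Therefore
$$r_++r_-\le\#\{\text{vertices}\}+\#\{\text{even edges}\}-C/3+9
=\#(\GD\cap\Z^2)-Z-C/3+9 .$$
Hence $Z+C=O(D)$.

Now pull the midpoints of the discordant edges and give them arbitrary signs.
In each quadrant such a midpoint has the sign of one end of its edge, and this
end is adjacent to both opposite vertices. So the number of regions of each
sign does not change. Then pull the remaining $Z+C$ integer points. Each step
adds a vertex of valence at most $4$ and deletes at most one edge, so it changes
the number of regions of each sign by $O(1)$.
\end{proof}

In the rest of Section \ref{s2} and in Section \ref{s3}, $\T$ is primitive. The
vertices of each triangle are then pairwise non-congruent.

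\subsection{Twisted edges}\label{s2.3}
Let $H(x)\in\F$ be $1$ for even $x$ and $0$ for odd $x$. This is the Harnack
distribution of signs. Since $H(x)=(1+x_1)(1+x_2)$, we have
\begin{equation}\label{eH}
H(x)+\det(v,x)=H(x+v)+H(v)+1 .
\end{equation}
For each triangle $t$ there is a unique affine function
$$a_t(x)=c_t+\det(u_t,x)$$
on $\F^2$ such that $\sigma=H+a_t$ at the vertices of $t$. I say that a vertex
is {\it cut off\/} in $t$ if its sign differs from the signs of the other two.
Formula \eqref{eH} gives the following.

\begin{prop}\label{cut}
A vertex $v$ of $t$ is cut off in $t$ in exactly one quadrant, namely $u_t+v$,
and there it has the sign $c_t+H(v)$. In particular, the ends of an edge $vw$
of $t$ have different signs exactly in the quadrants $u_t+v$ and $u_t+w$.\qed
\end{prop}

The common edge $vw$ of triangles $t$, $t'$ is {\it twisted\/} if
$a_t\ne a_{t'}$. In this case $a_t+a_{t'}$ is the only nonzero affine function
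vanishing at $v$ and $w$, so
\begin{equation}\label{etw}
u_{t'}=u_t+v+w,\qquad c_{t'}=c_t+\det(v,w).
\end{equation}
Note that $\det(v,w)=1$ exactly when both $v$ and $w$ are odd. By \ref{cut}, in
a quadrant where $v$ and $w$ have different signs, $v$ is cut off in exactly
one of $t$, $t'$ if the edge is twisted, and in both or neither if it is not.

\subsection{The matrix of twists}
Let $\Lambda$ be the symmetric matrix over $\F$, indexed by the vertices, which
is defined by
$$(\Lambda f)(v)=\sum_{vw\text{ twisted}}\bigl(f(v)+f(w)\bigr).$$
For a region $R$ let $\one_R$ be the indicator function of its set of vertices.

\begin{prop}\label{ker}
The functions $\one_R$, where $R$ runs over the inner regions of all quadrants,
are linearly independent and lie in the kernel of $\Lambda$. Consequently
$r_++r_-\le\#(\GD\cap\Z^2)$ and $\rk\Lambda=O(D)$.
\end{prop}

\begin{proof}
Fix an inner region $R$ and a vertex $v$. Consider the edges at $v$ with
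exactly one end in $R$. They do not lie on $\partial\GD$, and in the quadrant
of $R$ their ends have different signs. Count the pairs which consist of such
an edge and an adjacent triangle in which $v$ is cut off. Each triangle occurs
in $0$ or $2$ pairs. An edge occurs in an odd number of pairs exactly when it
is twisted. Hence $(\Lambda\one_R)(v)=0$.

Suppose that a sum of the functions $\one_R$ vanishes. Let $f_u$ be the part of
the sum which comes from the quadrant $u$. For a triangle $t=abc$ put
$$\gamma_t(a)=f_u(a)+f_u(b)=f_u(a)+f_u(c),\qquad u=u_t+a.$$
Then $0=\sum_u(f_u(a)+f_u(b))=\gamma_t(a)+\gamma_t(b)$. So $\gamma_t$ is a
constant. It equals the increment of $f_u$ along any edge of $t$, in any
quadrant $u$ where the ends of this edge have different signs. Hence it is the
same for adjacent triangles. It vanishes for a triangle with an edge on
$\partial\GD$. Thus each $f_u$ is constant, and therefore zero.
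\end{proof}

\subsection{Exceptional vertices}

\begin{prop}\label{X}
There is a set $X$ of $O(D)$ vertices, containing all the boundary ones, such
that each vertex outside $X$ is of one of two kinds:
\begin{enumerate}
\item a {\em free} vertex, which is an end of no twisted edge;
\item a {\em joint}, which is an end of exactly two twisted edges; their other
ends lie in $X$ and are congruent.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X_0$ index a basis of the column space of $\Lambda$. A row of $\Lambda$ is
determined by its entries in these columns. Divide the vertices outside $X_0$
into groups according to the set of vertices of $X_0$ to which they are joined
by twisted edges. The vertices of one group have equal rows. If the set is
empty, the row is zero and the vertices are free.

There are at most $6|X_0|$ other groups. To see this, choose one vertex in each.
At most $|X_0|$ of the sets have one element. The sets with two elements are
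the edges of a simple planar graph on $X_0$, so there are at most $3|X_0|$ of
them. If $m$ sets have three or more elements, we get a bipartite planar graph
which shows that $3m\le2(m+|X_0|)$.

Consider one of these groups which has at least five vertices. Its common row
vanishes in the columns of the group. Otherwise, by the symmetry of $\Lambda$,
all these entries would equal $1$ and $\T$ would contain the graph $K_5$. So
the vertices of the group have the same twisted neighbours, and their number is
even. This number is positive, and it is less than $3$ because $\T$ does not
contain $K_{3,3}$. Hence it is $2$.

Let $X$ consist of $X_0$, the boundary vertices, the groups of at most four
vertices, and the two twisted neighbours of each larger group of non-free
vertices. Going once around a joint and using \eqref{etw}, we see that its two
twisted neighbours are congruent.
\end{proof}

\subsection{A bound for the number of positive regions}
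Let $B$ be the union of the triangles with $c_t=1$. By \eqref{etw}, its
boundary consists of edges on $\partial\GD$ and of the twisted edges with two
odd ends. For a set $U\subset\R^2$ define its {\it excess\/} by
$$\ex U=\#\{\text{even points in }U\}-\#\{\text{odd points in }U\}.$$

\begin{prop}\label{bound}
If $J$ is the number of joints on $\partial B$, then
$$r_+\le\tfrac32k^2+\ex(\Int B)-\tfrac12J+O(D).$$
\end{prop}

\begin{proof}
At most $4|X|$ regions meet $X$; ignore them. All triangles $t$ at a free
vertex $v$ have the same $a_t$. By \ref{cut}, $v$ alone forms a region of the
sign $c_t+H(v)$ in the quadrant $u_t+v$.

By the independence in \ref{ker}, any other region $R$ contains a vertex which
is not free, hence a joint. Let $C\in X$ be a twisted neighbour of this joint.
Since $C\notin R$ and $(\Lambda\one_R)(C)=0$, a second twisted edge joins $C$
to $R$. So $R$ contains at least two joints.

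Let $A$ be a joint, $AC$ a twisted edge, and $t$, $t'$ the triangles at $AC$.
If a region contains $A$ and avoids $X$, then $A$ and $C$ have different signs
in its quadrant. By \ref{cut} and \eqref{etw}, this quadrant is $u_t+A$ or
$u_{t'}+A$, and the sign of the region is $c_t+H(A)$ or $c_{t'}+H(A)$
respectively. Charge each positive region of this kind to two of its joints,
one half to each.

Put $\beta(v)=1$, $\frac12$ or $0$ according as $v$ lies in $\Int B$, on
$\partial B$ or outside $B$. We have shown that a vertex $v\notin X$ accounts
for at most $\beta(v)$ positive regions if it is even, and for at most
$1-\beta(v)$ if it is odd. The vertices outside $X$ on $\partial B$ are odd
joints, and $\GD$ contains $\frac32k^2+O(k)$ odd points. It remains to sum.
\end{proof}

\section{Kites}\label{s3}

From now on, until the end of Section \ref{s4}, we consider a sequence of
triangulations with signs for which $k\to\infty$ and $D=o(k^2)$.

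\subsection{The excess of a convex set}

\begin{prop}\label{conv}
A bounded convex set has excess at most $1$.
\end{prop}

\begin{proof}
Order its even points lexicographically. The midpoint of two consecutive ones
is an integer point of the set and lies strictly between them in this order.
So these midpoints are odd and distinct.
\end{proof}

\subsection{Darts}
Consider the plane graph with the set of vertices $X$ and the following edges:
the edges of $\T$ in $\partial B\cup\partial\GD$ with both ends in $X$, and the
paths $CAC'$ in $\partial B$ through joints $A$. Each of its faces lies either
in $B$ or outside $B$. Since $C\equiv C'$, these two vertices are not joined by
an edge of $\T$. So a face which is a digon is a quadrilateral $CAC'A'$ with
odd vertices and primitive sides, where $A$ and $A'$ are joints. Call it a
{\it lens\/} with the {\it tips\/} $C$, $C'$.

By Euler's formula, the faces which are not lenses have $O(D)$ sides in total.
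By planarity there are $O(D)$ pairs of tips, and for each pair at most two
lenses contain the segment $CC'$ in their closure. Call the other lenses
{\it darts}. In a dart one joint lies inside the triangle formed by the tips
and the other joint. The diagonal $AA'$ cuts it into two triangles.

The faces which are not darts can be cut into $O(D)$ convex sets. Each joint on
$\partial B$ belongs to just one face in $B$. Hence \ref{bound} and \ref{conv}
give
\begin{equation}\label{edart}
r_+\le\tfrac32k^2+\sum_{\text{darts }Q\subset B}\bigl(\ex(\Int Q)-1\bigr)+O(D).
\end{equation}

\begin{prop}\label{good}
A dart $Q$ has $\ex(\Int Q)\le2$. If equality holds, then $AA'$ is primitive,
and the areas of the triangles $CAA'$ and $C'AA'$ are congruent to $3$
modulo~$4$.
\end{prop}

\begin{proof}
Each of the two open triangles is convex, and so is its union with the open
segment $AA'$. By \ref{conv} the excess is at most $2$. In the case of
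equality, both triangles have excess $1$ and the segment has excess $0$.

Suppose that the segment contains an even point. Then even and odd points
alternate along it, and since its ends are odd, its excess is $1$. So it
contains no even points, and hence no integer points at all. Each triangle
therefore has primitive sides and an odd number $I$ of interior integer points.
By Pick's formula its area is $2I+1$.
\end{proof}

Call a dart {\it good\/} if it lies in $B$ and has excess $2$. Two good darts
have no common joint. By \eqref{edart}, $r_+$ exceeds $\frac32k^2$ by at most
the number of good darts plus $O(D)$.

\subsection{Grouping darts into kites}
A line through two integer points is called a {\it row}. A row is {\it odd\/}
if it contains no even point, and {\it even\/} otherwise. On an even row every
second integer point is even. Parallel rows are alternately even and odd.
The {\it height\/} of an integer point over a row is the number of steps
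between the row and the parallel row through the point.

A {\it kite\/} is a non-convex quadrilateral made of two integer triangles with
a common side, its {\it base}, such that:
\begin{enumerate}
\item the base lies on an odd row;
\item the heights of the two triangles are congruent to $3$ modulo $4$ and do
not exceed the length $L$ of the base.
\end{enumerate}
The {\it weight\/} of a kite $K$ is $m(K)=L/3$ if one of the heights equals
$3$, and $m(K)=L/2$ otherwise.

\begin{prop}\label{kites}
There is a collection of $o(k^2)$ kites with disjoint interiors, whose sides
are edges of $\T$, such that
$$r_+\le\tfrac32k^2+\sum_Km(K)+o(k^2).$$
\end{prop}

\begin{proof}
Put $\theta=D/k^2$ and $N=\lceil\theta^{-1/4}\rceil$. At most $4k^2/N=o(k^2)$
darts have area greater than $N$. Call a good dart of area at most $N$
{\it small}. It suffices to count the small darts. Note that the heights of
their tips over the diagonal $AA'$ are at most $N$.

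Call a maximal chain of darts, in which neighbours share a path $CAC'$, a
{\it fan}. A fan ends at faces which are not darts, so there are $O(D)$ fans.
Number the joints $A_0,A_1,\dots$ of a fan so that $A_i$ lies inside the
triangle $CA_{i+1}C'$. The areas $a_i$ of the triangles $CA_iC'$ form an
increasing sequence of positive integers. List the small darts of the fan in
this order. Break the list into {\it runs\/} at the places where the row
containing the diagonal changes.

Suppose that the row changes between the darts with diagonals $A_iA_{i+1}$ and
$A_jA_{j+1}$. Then one of $A_i$, $A_{i+1}$, say $P$, is off the row
$A_jA_{j+1}$. Write $P=\lambda A_j+(1-\lambda)P'$ with $P'\in CC'$. The height
of $P$ over this row is at least $1$, and the heights of $C$ and $C'$ are at
most $N$. So $1-\lambda\ge1/N$ and
$$a_j-a_i\ge a_j/N .$$
At the $\mu$-th change we have $a_j\ge\mu$. The intervals $[i,j]$ of different
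changes do not overlap. Hence a fan of area $S$ has at most $1+\sqrt{2NS}$
runs. By the Cauchy--Schwarz inequality, the total number of runs is
$$M=O(D+k\sqrt{ND}),\qquad\text{so that}\qquad NM=O(\theta^{1/8}k^2)=o(k^2).$$

The part of a fan from the first to the last dart of a run is a non-convex
quadrilateral. Its interior diagonal, of some length $L$, contains the
diagonals of the darts of the run. It lies on an odd row, since this row
contains two consecutive odd points. The heights of the tips are congruent to
$3$ modulo $4$ by \ref{good}. Discard the runs with $L<N$; together they
contain at most $NM$ darts. The remaining quadrilaterals are kites.

The diagonals of the small darts of a run are disjoint closed unit segments of
the base. So there are at most $L/2+1$ of them. If a tip has height $3$, choose
integer affine coordinates in which it is $(0,3)$ and the base is on the
$x$-axis. The sides of the darts are primitive, so no joint on the base has
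abscissa divisible by $3$. The segments are then of the form $[3j+1,3j+2]$, and
there are at most $L/3+1$ of them.
\end{proof}

\section{Packing kites}\label{s4}

\subsection{The coarse triangulation}\label{s4.1}
Take the kites of \ref{kites}. There is a triangulation $\U$ of $\GD$ whose
vertices are the corners of $\GD$ and of the kites, and which has both halves
of each kite among its triangles. It has $M=o(k^2)$ triangles. The triangles
which do not lie in kites will be called {\it outer}.

If $\T$ is convex, then $\U$ can be chosen convex. Indeed, take a generic
function convexifying $\T$, restrict it to these corners, and pass to the lower
convex hull. The sides of the kites remain edges, because they are edges of
$\T$. A kite is not convex and contains no corners except its own, so it is
divided by its base.

Denote the area of a triangle $T$ by $|T|$. By H\"older's inequality,
\begin{equation}\label{eerr}
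\sum_{T\in\U}\sqrt{|T|}\,\log(2|T|)
=O\Bigl(\sum_{T\in\U}|T|^{2/3}\Bigr)=O(M^{1/3}k^{4/3})=o(k^2).
\end{equation}

\subsection{Counting points by rows}
Let $\lambda=1$ or $2$. For an integer triangle $T$ put
$$S_\lambda(T)=\#\{\text{odd points of }T\}-\lambda\,\#\{\text{even points of }T\}.$$
Here a point on a side is counted with the weight $\frac12$, and a vertex with
its angle divided by $2\pi$. Then
\begin{equation}\label{etot}
\sum_{T\in\U}S_\lambda(T)=\tfrac12(3-\lambda)k^2+O(k).
\end{equation}

Fix a rational direction $v$ and consider the rows parallel to $v$. The row
through the middle vertex of $T$ is its {\it main row}. Let $h,h'\ge0$ be the
heights of the other two vertices over it. One of them is zero if $T$ has a
side parallel to $v$. The {\it width\/} of $T$ is $h+h'$, and the main row
meets $T$ in a segment of length $L_v(T)=|T|/(h+h')$.

\begin{prop}\label{rows}
$S_\lambda(T)=L_v(T)\bigl(s_\lambda(h)+s_\lambda(h')\bigr)+O(h+h')$, where
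$$s_\lambda(h)=\frac{(3-\lambda)h}8\ \text{ for even }h,\qquad
s_\lambda(h)=\frac{(3-\lambda)h}8\pm\frac{1+\lambda}{8h}\ \text{ for odd }h.$$
The sign is $+$ if the main row is odd and $-$ if it is even.
\end{prop}

\begin{proof}
A row contributes its length times $\frac{3-\lambda}4\pm\frac{1+\lambda}4$, up
to $O(1)$, with $+$ for odd rows. The $j$-th row on the way to a vertex of
height $h$ has length $L_v(T)(1-j/h)$. Now use
$$\frac12+\sum_{j=1}^h\Bigl(1-\frac jh\Bigr)=\frac h2,\qquad
\frac12+\sum_{j=1}^h(-1)^j\Bigl(1-\frac jh\Bigr)=
\begin{cases}1/(2h),&h\text{ odd},\\0,&h\text{ even}.\end{cases}\qedhere$$
\end{proof}

For an odd main row and odd $h\ge3$ we get $s_1(h)\ge\frac56$ and
$s_2(h)\ge\frac12$. For $h\ge7$ we get $s_1(h)\ge\frac74$ and
$s_2(h)\ge\frac78$. The height of a half $T$ of a kite is at most
$\sqrt{|T|}$. So, by \eqref{eerr},
\begin{equation}\label{ekite}
\sum_{T\text{ in kites}}S_1(T)\ge5\sum_Km(K)-o(k^2),\qquad
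\sum_{T\text{ in kites}}S_2(T)\ge3\sum_Km(K)-o(k^2).
\end{equation}

\begin{prop}[Arbitrary packings]\label{pack1}
$\sum_Km(K)\le\frac15k^2+o(k^2)$.
\end{prop}

\begin{proof}
Applying \ref{conv} to the interior and to the open sides of an outer triangle
$T$, we get $S_1(T)\ge-3$. Combine this with \eqref{etot} and \eqref{ekite}.
\end{proof}

\subsection{Blocks}\label{s4.3}
Fix a direction $v$. A {\it block\/} of direction $v$ is one of the following:
\begin{enumerate}
\item a triangle of $\U$ with no side parallel to $v$ (a {\it simple\/} block);
\item the two triangles at an interior edge parallel to $v$ (a {\it double\/}
block);
\item a triangle with a side parallel to $v$ on $\partial\GD$ (a
{\it boundary\/} block).
\end{enumerate}
A block $b$ has a main row, which meets it in a segment of length $L(b)$. The
main row of a boundary block is even. A simple or double block has two heights
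$h,h'\ge1$. It is {\it odd\/} if its main row is odd, and then we put
$$c(b)=L(b)\,(1/h+1/h').$$
It is {\it bad\/} if its main row is even and $h=h'=1$. A kite is an odd double
block.

For a simple odd block $T$ we have $c=|T|/(hh')$. Call a simple block $T$
{\it essential\/} if $2hh'\le|T|$. Call all double and boundary blocks
essential. A triangle is a simple bad block for at most three directions, so
there are $O(M)$ bad blocks of all directions.

Assign to each triangle $T$ a {\it principal direction\/} in which its width is
at most $2\sqrt{|T|}$. For a half of a kite take the direction of the base. For
an outer triangle such a direction exists by Minkowski's theorem.

\begin{prop}\label{ess}
The sum of $L_v(T)$ over all triangles $T$ and all non-principal directions $v$
for which $T$ belongs to an essential block is $o(k^2)$.
\end{prop}

\begin{proof}
A segment of length $L$ in a non-principal direction has width at least $L$ in
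the principal one. So each term is at most $2\sqrt{|T|}$. By \eqref{eerr} it is
enough to show that $T$ is an essential simple block for $O(\log(2|T|))$
directions.

Fix the middle vertex and the order of the other two. If $(h,h')$ and $(g,g')$
are the heights for two different directions, then $|hg'-gh'|$ is a nonzero
multiple of $|T|$. If both blocks are essential and $h\le g<2h$, then
$hg'\le gg'<|T|$ and $gh'<2hh'\le|T|$, which is impossible. So the first height
at least doubles from one such direction to the next, and it is at most $|T|$.
\end{proof}

Let $\mathcal C$ be the sum of $c(b)$ over the essential odd blocks of all
directions, the kites excepted. Let $\mathcal L$ be the sum of $L(b)$ over the
essential bad blocks of all directions.

\begin{prop}\label{outer}
$\displaystyle\sum_{T\text{ outer}}S_2(T)\ge\tfrac12(\mathcal C-\mathcal L)-o(k^2)$.
\end{prop}

\begin{proof}
Put $t(0)=0$. If the main row is odd, put $t(h)=1/(2h)$ for $h\ge1$. If it is
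even, put $t(1)=-\frac14$ and $t(h)=\frac14$ for $h\ge2$. The formulas of
\ref{rows} show that $s_2(h)\ge t(h)$ in all cases. Write
$$t_v(T)=L_v(T)\bigl(t(h)+t(h')\bigr).$$
Then $|t_v(T)|\le L_v(T)$. If $T$ is an inessential block, then $t_v(T)\ge-1$,
since a negative value requires $h=h'=1$ and $|T|=1$.

Apply \ref{rows} in the principal direction of each outer triangle, and use
\eqref{eerr} and \ref{ess}. We get
$$\sum_{T\text{ outer}}S_2(T)\ge\sum t_v(T)-o(k^2),$$
where the sum on the right is over the pairs $(T,v)$ such that $T$ is outer and
belongs to an essential block of direction $v$.

Group this sum by blocks. The essential blocks which contain a half of a kite,
but are not kites, have total length $o(k^2)$ by \ref{ess}. The boundary blocks
have total length $6k$. Among the remaining blocks, an odd one gives $c(b)/2$,
a bad one gives $-L(b)/2$, and any other gives a nonnegative number.
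\end{proof}

\subsection{The convexity inequality}
This is the only estimate which uses convexity.

\begin{prop}\label{ineq}
If $\U$ is convex, then $\mathcal L\le\mathcal C+O(M)$.
\end{prop}

\begin{proof}
Let $\nu$ convexify $\U$. The derivative of $\nu$ along a direction $v$ is
constant on each block of direction $v$. Call it the {\it slope\/} of the
block. As a linear function of the values of $\nu$ at the vertices, the slope
involves exactly the three vertices of a simple block, and exactly the two ends
of the edge parallel to $v$ in the other cases. So we may perturb $\nu$ and
assume that different blocks of one direction have different slopes.

Fix $v$ and make it horizontal by an element of $GL_2(\Z)$. The row $y=j$ is
then odd if and only if $j$ is odd. Put
$$\Phi(\tau,y)=\max_x\bigl(\tau x-\nu(x,y)\bigr).$$
This function is concave in $y$. If $\tau$ is not a slope, the maximum on the
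row $j$ is attained at a single point $x_j(\tau)=\partial_\tau\Phi(\tau,j)$.
When $\tau$ passes the slope of a block, $x_j$ increases by the length of the
intersection of this block with the row $j$.

Let $r$ be an odd row which meets $\GD$. The corners of $\GD$ are even, so the
rows $r\pm1$ meet $\GD$ too. The function
$$\kappa_r(\tau)=2\Phi(\tau,r)-\Phi(\tau,r-1)-\Phi(\tau,r+1)$$
is continuous, piecewise linear and nonnegative. Its derivative is
$2x_r-x_{r-1}-x_{r+1}$. It has the following properties.

(a) The jump of $\kappa_r'$ equals $c(b)$ at the slope of a block $b$ with the
main row $r$. It equals $-L(b)$ at the slope of a bad block $b$ with the main
row $r\pm1$. All other jumps are nonpositive. Indeed, on the rows which meet a
block, the length of the intersection is linear on each side of the main row
and vanishes at the extreme vertices off the main row.

(b) Since $\GD$ is convex, $\kappa_r'\le0$ near $-\infty$ and $\kappa_r'\ge0$
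near $+\infty$.

(c) Call a number $\tau$, which is not a slope, {\it $r$-flat\/} if
$(x_r(\tau),r)$ is not a vertex of $\U$. This point is then interior to a
non-horizontal edge, which reaches the rows $r-1$ and $r+1$. The maximum
defining $\Phi(\tau,y)$ is attained on this edge for all $y\in[r-1,r+1]$.
Hence $\kappa_r(\tau)=0$.

(d) The numbers just before and just after the slope of a kite based on the row
$r\pm2$ are $r$-flat. Indeed, the heights of a kite are at least $3$, so the
row $r$ crosses two of its sides at interior points. Likewise, the numbers on
at least one side of the slope of a simple block with the main row $r$ are
$r$-flat.

Define a weight $\omega_r\colon\R\to[0,1]$ as follows. It equals $0$ at the
slopes of the kites based on the row $r$, and $1$ at the slopes of the kites
based on the rows $r\pm2$. It is linear between consecutive points of these two
kinds, and constant before the first and after the last. If there are no such
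points, put $\omega_r=1$. Then
\begin{equation}\label{eom}
\omega_r+\omega_{r+2}\ge1 .
\end{equation}
To check this, let $\psi$ be defined in the same way from the kites on the rows
$r$ and $r+2$ only, with the values $0$ and $1$ respectively. Comparing the
values at the nodes, we see that $\omega_r\ge\psi$ and
$\omega_{r+2}\ge1-\psi$. (If these two rows carry no kites, both weights
equal $1$.)

The complement of the set of $r$-flat numbers is a union of disjoint closed
intervals, some of which may be points or unbounded. Let $I$ be one of them
which contains the slope of an essential bad block with the main row $r\pm1$.
By (d), $I$ contains no slope of a kite based on $r\pm2$. So $\omega_r$ is
convex in a neighbourhood of $I$. Write $[\,\cdot\,]_\tau$ for the jump at
$\tau$. Summation by parts gives
$$\sum_{\tau\in I}\omega_r(\tau)\,[\kappa_r']_\tau
=\bigl(\omega_r\kappa_r'-\omega_r'\kappa_r\bigr)\Big|_{\partial I}
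+\sum_{\tau\in I}\kappa_r(\tau)\,[\omega_r']_\tau\ \ge\ 0 .$$
Here the boundary term is evaluated just outside $I$. It vanishes at a finite
end by (c), and it is nonnegative at an infinite end by (b).

Now apply (a), remembering that $\omega_r\le1$ and that $\omega_r$ vanishes at
the kites based on $r$. We obtain
\begin{equation}\label{eI}
\sum_b\omega_r(\tau_b)\,L(b)\le\sum_{b'}c(b').
\end{equation}
Here $\tau_b$ is the slope of $b$; the block $b$ runs over the essential bad
blocks with the main row $r\pm1$ and slope in $I$; and $b'$ runs over the
blocks with the main row $r$ and slope in $I$, the kites excepted. By (d), the
slope of a simple block $b'$ is an end of $I$. So there are at most two
inessential $b'$, and each of them has $c(b')<2$.

Sum \eqref{eI} over all $v$, $r$ and $I$. There are $O(M)$ inequalities, since
each bad block determines two intervals. A bad block $b$ with the main row $e$
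occurs on the left with the total weight
$\omega_{e-1}(\tau_b)+\omega_{e+1}(\tau_b)$, which is at least $1$ by
\eqref{eom}. Each odd block occurs on the right at most once.
\end{proof}

\begin{prop}[Convex packings]\label{pack2}
If $\T$ is convex, then $\sum_Km(K)\le\frac16k^2+o(k^2)$.
\end{prop}

\begin{proof}
By \ref{outer} and \ref{ineq}, the sum of $S_2$ over the outer triangles is at
least $-o(k^2)$. Combine this with \eqref{etot} and \eqref{ekite}.
\end{proof}

\subsection{Proof of the Main Theorem}
If \ref{main} fails for some $\varepsilon$, there is a sequence of
counterexamples with $k\to\infty$ and $D=o(k^2)$. Reversing all signs if
necessary, we may assume that $r_+=\max(p,n)+O(k)$. By \ref{prim} we may assume
that the triangulations are primitive, at the cost of changing $r_\pm$ by
$o(k^2)$. Then \ref{kites} and \ref{pack1} give
$r_+\le(\frac32+\frac15)k^2+o(k^2)$. In the convex case, \ref{kites} and
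\ref{pack2} give $r_+\le(\frac32+\frac16)k^2+o(k^2)$. This is a
contradiction.\qed

\section{Construction of extremal curves}\label{s5}

\subsection{Signs on a quadrilateral}
Suppose that the interior of $\GD$ contains $M$ quadrilaterals with disjoint
interiors, each of the following form. It is the union of two triangles with
the common side from $(x,y)$ to $(x+L,y)$ and with the third vertices
$C=(z,y+3)$ and $C'=(z',y-3)$, where
$$y\ \text{is odd},\qquad x,\ z,\ z'\ \text{are }1\text{ modulo }6,\qquad
L\ \text{is divisible by }6 .$$
In each of them join $C$ and $C'$ to all the points $(x+j,y)$ with $0<j<L$ and
$j$ not divisible by $3$. These segments are primitive. Let $\T$ be a primitive
triangulation containing them.

\begin{prop}\label{signs}
There are signs at the vertices of $\T$ for which
$$r_+=\tfrac32k^2+\tfrac13\sum L+O(M+k),\qquad
r_-=\tfrac12k^2-\tfrac13\sum L+O(M+k).$$
\end{prop}

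\begin{proof}
In a quadrilateral, denote the chosen points by $A_1,A_2,\dots,A_{2L/3}$ from
left to right. The paths $CA_iC'$ bound $2L/3-1$ lenses. The function
$f_i(w)=\det(w+C,A_i+C)$ vanishes at $C$, $C'$ and $A_i$, and $f_i(0)=1$. The
parities of the abscissas of the $A_i$ repeat the pattern even, odd, odd, even.
So the sum of all the $f_i$ is zero. Put $\sigma=H+f_1+\dots+f_i$ on the closed
$i$-th lens, and $\sigma=H$ outside all lenses. These definitions agree on
common vertices.

The lenses with odd $i$ have $c_t=1$, and all other triangles have $c_t=0$.
There are $L/3$ lenses with odd $i$. Each consists of two triangles of area $3$
with primitive sides and odd vertices. Such a triangle has one interior integer
point, its centroid, and this point is even.

By \ref{cut}, each interior vertex $w$ other than the $A_i$ and the tips forms
a region by itself, of the sign $c_t+H(w)$. Compare this with the distribution
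$H$, for which all interior odd points give positive regions and all interior
even points give negative ones. In each quadrilateral the points $A_i$ and the
tips lose $2L/3+O(1)$ positive regions, and $2L/3$ even points change their
regions from negative to positive.

Each lens gives one more region. Let its function be $c+\det(u,\cdot)$, and
consider the quadrant $u+C$. Let $A$ be one of the two points $A_i$ of the
lens. By \eqref{etw}, the triangles $t$ at $A$ outside the lens have
$u_t+A=u+C$ and $c_t=c+1$. So $A$ has the sign $c+1$, and all its neighbours
outside the lens, together with $C$ and $C'$, have the opposite sign. Hence the
region of $A$ stays in the closed lens and avoids the tips. Adjacent lenses use
different quadrants, so all these regions are distinct. This gives $L/3$
positive and $L/3-1$ negative regions.

We have proved both formulas with $\ge$ in place of equality. The reverse
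inequalities follow from $r_++r_-\le2k^2+O(k)$, see \ref{ker}.
\end{proof}

\subsection{Two packings}
The packings are those of Figure \ref{fig}.

For the convex one, translate the rhombus with vertices $(\pm1,0)$, $(0,\pm3)$
by the lattice generated by $(2,0)$ and $(1,4)$. The closed ellipse
$9x^2+y^2\le9$ contains no vertices of the translates other than these four. So
the rhombi are cells of the subdivision defined by the values of $9x^2+y^2$ at
their vertices. There is a horizontal diagonal of length $2$ for every $8$
units of Euclidean area.

For the other one, translate the parallelogram with vertices $(0,0)$, $(3,3)$,
$(9,0)$, $(6,-3)$ by the lattice generated by $(5,2)$ and $(0,6)$. In the
coordinates $\frac13(x+2y)$, $\frac13(x-y)$ the parallelogram is the square
$[0,3]^2$, and the lattice is generated by $(3,1)$ and $(1,-3)$. Each nonzero
vector of this lattice has a coordinate of absolute value at least $3$, so the
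interiors are disjoint. There is a horizontal diagonal of length $9$ for every
$30$ units of Euclidean area.

\subsection{Proof of \ref{sharp}}
Let $m=\lfloor\sqrt k\rfloor$. Apply the map $(x,y)\mapsto(6mx+1,y+1)$ to
either packing. Keep the quadrilaterals which lie in $\GD$ at distance more
than $10m$ from its boundary. They satisfy the conditions preceding
\ref{signs}, and $M=O(k^{3/2})$. Up to $O(k^{3/2})$, the sum $\sum L$ equals
$\frac12k^2$ for the rhombi and $\frac35k^2$ for the parallelograms. So
\ref{signs} gives $r_++r_-=2k^2+O(k^{3/2})$, and $r_+$ equals $\frac53k^2$ or
$\frac{17}{10}k^2$ with the same error.

For the rhombi, $\T$ can be chosen convex. Take the values of the transformed
quadratic function at the vertices of the rhombi kept and at the corners of
$\GD$. They define a convex subdivision of $\GD$ having these rhombi as cells.
Pull the centres of the rhombi, then the other integer points of their
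horizontal diagonals, and then all other integer points of $\GD$.

To prescribe the larger of $p$ and $n$, make the same construction in the
triangle with vertices $(1,1)$, $(2k-2,1)$, $(1,2k-2)$. Extend the
triangulation to $\GD$ using only the corners of $\GD$ as new vertices. In the
convex case this is done by assigning large values to them. Give the three
corners one and the same sign. Then the coordinate axes lie in one component of
the complement of the curve. This is the non-orientable component, and we can
choose its sign at will.\qed

\section{Proof of the corollaries}\label{s6}

\subsection{Proof of \ref{corA}}\label{s6.1}
Take $\eta<1$ from \ref{main} for $\varepsilon=\frac1{100}$. Choose $c>1$ so
that
$$(2-\eta)c^2<2,\qquad\left(\tfrac53+\tfrac1{100}\right)c^2<\tfrac{17}{10}.$$
Suppose that the first curve of \ref{sharp} is isotopic to a convex T-curve of
degree at most $2ck$. This degree is even, say $2k'$, since the curve has no
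one-sided component. The curve has $(2-o(1))k^2$ ovals. So for large $k$ we
have $k'>1/\eta$, and the number of ovals is at least $(2-\eta)k'^2$. Then
\ref{main} gives $\max(p,n)\le(\frac53+\frac1{100})c^2k^2$, contrary to
\ref{sharp}.\qed

\subsection{Proof of \ref{corB}}
Brugall\'e \cite[Theorem 1.1]{Bru} constructed nonsingular real algebraic
curves of all degrees $2k$ with $p=(\frac74+o(1))k^2$. The Petrovsky inequality
\begin{equation}\label{ePet}
|p-n|\le\tfrac32k(k-1)+1
\end{equation}
shows that they have at least $(2-o(1))k^2$ ovals. Repeat the argument of
Section \ref{s6.1}, with $\frac{17}{10}$ and $\frac74$ in place of $\frac53$
and $\frac{17}{10}$.\qed

\subsection{Proof of \ref{corC}}
Itenberg and Shustin \cite{IS} proved that \eqref{ePet} holds for all T-curves,
convex or not. Take $\eta$ as in Section \ref{s6.1}. If $p+n\ge(2-\eta)k^2$,
then $\max(p,n)\le(\frac{17}{10}+\frac1{100})k^2$ by \ref{main}. Otherwise
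\eqref{ePet} gives $\max(p,n)\le(\frac74-\frac\eta2)k^2$.\qed

\begin{thebibliography}{99}

\bibitem{Bih} F.~Bihan, {\it Asymptotiques de nombres de Betti d'hypersurfaces
projectives r\'eelles}, arXiv:math/0312259.

\bibitem{Bru} E.~Brugall\'e, {\it Real plane algebraic curves with
asymptotically maximal number of even ovals}, Duke Math. J. {\bf 131} (2006),
575--587.

\bibitem{DW} J.~A.~De Loera and F.~J.~Wicklin, {\it On the need of convexity in
patchworking}, Adv. in Appl. Math. {\bf 20} (1998), 188--219.

\bibitem{Dem} A.~Demory, {\it Non-primitive combinatorial patchworking of
maximal real algebraic plane curves}, arXiv:2612.02308.

\bibitem{G} Z.~Geiselmann, M.~Joswig, L.~Kastner, K.~Mundinger, S.~Pokutta,
C.~Spiegel, M.~Wack and M.~Zimmer, {\it Limits of combinatorial patchworking},
arXiv:2602.06888.

\bibitem{Haas95} B.~Haas, {\it Les multilucarnes: nouveaux contre-exemples \`a
la conjecture de Ragsdale}, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 320}
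(1995), 1507--1512.

\bibitem{Haas97} B.~Haas, {\it Real algebraic curves and combinatorial
constructions}, Ph.D. thesis, Universit\"at Basel, 1997.

\bibitem{It93} I.~Itenberg, {\it Contre-exemples \`a la conjecture de
Ragsdale}, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 317} (1993), 277--282.

\bibitem{It01} I.~Itenberg, {\it On the number of even ovals of a nonsingular
curve of even degree in $\R P^2$}, Topology, ergodic theory, real algebraic
geometry, Amer. Math. Soc. Transl. Ser. 2, vol. 202, 2001, 121--129.

\bibitem{IS} I.~Itenberg and E.~Shustin, {\it Viro theorem and topology of real
and complex combinatorial hypersurfaces}, Israel J. Math. {\bf 133} (2003),
189--238.

\bibitem{Pet} I.~Petrowsky, {\it On the topology of real plane algebraic
curves}, Ann. of Math. {\bf 39} (1938), 189--209.

\bibitem{Rag} V.~Ragsdale, {\it On the arrangement of the real branches of
plane algebraic curves}, Amer. J. Math. {\bf 28} (1906), 377--404.

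\bibitem{RS} A.~Renaudineau and K.~Shaw, {\it Bounding the Betti numbers of
real hypersurfaces near the tropical limit}, Ann. Sci. \'Ec. Norm. Sup\'er.
{\bf 56} (2023), 945--980.

\bibitem{San} F.~Santos, {\it Improved counterexamples to the Ragsdale
conjecture}, preprint, 1994; quoted here from \cite{Bru}.

\bibitem{Viro} O.~Viro, {\it Patchworking real algebraic varieties},
arXiv:math/0611382.

\end{thebibliography}
\end{document}
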